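\documentclass[10pt,a4paper,twoside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\re}{Re}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathcal X}
\newcommand{\e}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\title{Light Rays in Class A Spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every time-periodic contact flow close to the geodesic flow of the round $2$-sphere is smoothly conjugate to the light ray flow of a class A spacetime. The spacetime can be chosen stationary if the flow is autonomous, and static if it is also reversible. In these two cases the round metric may be replaced by any metric of positive curvature. It follows that all infinitesimal Zollfrei deformations of compactified $(2+1)$-dimensional Minkowski space are integrable. The static case says that every reversible Finsler geodesic flow close to that of a convex surface is conjugate to a Riemannian one. As applications we obtain convex surfaces with positive metric entropy, arbitrarily close to the round sphere, and the $C^\infty$ closing lemma for geodesic flows of convex surfaces.
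\end{abstract}

\maketitle

\section{Introduction}

Little is known about how the geodesics of a compact Lorentzian manifold can behave. Suhr \cite{suhr} singled out the class A spacetimes as a family for which a theory can be built. These are the compact vicious spacetimes whose Abelian cover is globally hyperbolic. He showed that they are mapping tori, covered by the spatially closed time-periodic spacetimes of Galloway \cite{gal}. Aubry--Mather theory \cite{suhram} then provides geodesics which every class A spacetime has to contain. We take up the complementary question of which dynamics the geodesics can have. We answer it for the light rays near the basic example in dimension three, the Einstein universe $(\R\times S^2,-dt^2+g_{\mathrm{round}})$.

The light rays of a spacetime $\R\times S^2$ are the orbits of a time-dependent contact Hamiltonian on the unit cotangent bundle of $S^2$. Only very special Hamiltonians arise in this way: a general one is a function of four variables, while a metric depends on three. In particular, a metric cannot be perturbed locally in phase space. This is the well known reason why many theorems on Hamiltonian and Reeb flows have no counterpart for geodesic flows.

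Our main result, theorem \ref{main}, says that this restriction disappears after a change of coordinates in phase space. Every time-periodic contact Hamiltonian close to the round one is smoothly conjugate to the Hamiltonian of a Lorentzian metric, and all symmetries can be preserved. For time-independent Hamiltonians the same holds near every metric of positive curvature on $S^2$. Theorem \ref{curves} is a version for curves of metrics.

The first applications are Lorentzian. A metric is called Zollfrei if all its light rays are closed. Guillemin \cite{gu89} studied the Zollfrei deformations of compactified Minkowski space $M_{2,1}$ and found a large space of infinitesimal ones. Corollary \ref{zoll} shows that all of them are tangent to smooth curves of Zollfrei metrics. Hence there are spacetimes which are not conformally flat and in which every light cone refocuses in a point, exactly as in the Einstein universe (corollary \ref{wieder}). The Lorentzian analogue of Green's theorem on Wiedersehen surfaces is therefore false.

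The other applications come from static spacetimes and concern convex surfaces, by which we mean smooth metrics of positive curvature on $S^2$. Every reversible Finsler geodesic flow close to that of a convex surface is conjugate to a Riemannian geodesic flow (corollary \ref{finsler}). This lets us transfer perturbation results from contact dynamics to Riemannian metrics. We obtain:
\begin{itemize}
\item convex surfaces whose geodesic flow has positive metric entropy (corollary \ref{entropy});
\item the $C^\infty$ closing lemma for convex surfaces, so that generically the closed geodesics are dense in the unit tangent bundle (corollary \ref{closing});
\item nontrivial deformations of every convex surface which preserve the geodesic flow up to smooth conjugacy (corollary \ref{flex}).
\end{itemize}
To our knowledge the first two problems, as well as the integrability problem for $M_{2,1}$, have been open.

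The proof is a Newton iteration. Its linearized equation is $R=\X u+w$, where $\X$ is the derivative along the flow and $w$ has to be a variation of the metric. By duality, solving it amounts to estimating a function with only positive Fourier modes in the fibres by its derivative along the flow. Positive curvature gives such an estimate, whether or not the orbits are closed. The main work is to obtain it in Sobolev spaces of all orders on one fixed neighborhood of the given metric.

In section \ref{notions} we fix the notation, and section \ref{preceding} reviews earlier work. Section \ref{results} contains the two theorems and the proofs of their corollaries. Section \ref{iteration} reduces the theorems to the linear problem, which is solved in section \ref{linear}. An appendix collects some commutator estimates.

\section{Geometric Notions and Notation}\label{notions}

Metrics, maps and functions are smooth unless a Sobolev norm indicates otherwise. The $L^2$ norm is written $\|\cdot\|$.

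\subsection{Riemannian structures}

Let $g_0$ be a metric on $S^2$ with curvature $K\ge K_0>0$. We use $g_0$ to identify vectors and covectors. Let $Y$ be the unit cotangent bundle, with its Liouville form $\alpha$ and the reversal $\iota(x,p)=(x,-p)$. Let $X$ be the geodesic vector field, $V$ the generator of the rotation of the fibres, and $W:=[V,X]$. These fields preserve the Liouville measure and satisfy
$$[V,W]=-X,\qquad [X,W]=KV.$$
Set $J:=-iV$. A complex function on $Y$ splits as $f=\sum_{j\in\Z}f_j$ with $Jf_j=jf_j$. We call $f_j$ the \emph{mode} $j$ of $f$, and we write $\Omega_j$ for the smooth functions with $f=f_j$. The operators $\eta_\pm:=\frac12(X\mp iW)$ of Guillemin and Kazhdan \cite{gk} map $\Omega_j$ to $\Omega_{j\pm1}$. They satisfy $\eta_+^*=-\eta_-$ and $[\eta_+,\eta_-]=-\frac12KJ$, so that
\begin{equation}\label{gk}
\|\eta_-f\|^2=\|\eta_+f\|^2+\tfrac j2\langle Kf,f\rangle\qquad(f\in\Omega_j).
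\end{equation}
They are elliptic on each $\Omega_j$. Together with the Riemann--Roch theorem this gives the following standard facts.

\begin{lemma}\label{eta}
Let $j\ge1$. Then $\eta_-$ is injective on $\Omega_j$. The map $\eta_+\colon\Omega_j\to\Omega_{j+1}$ has a continuous right inverse, and its kernel has dimension $2j+1$.
\end{lemma}

\subsection{Hamiltonians}

A \emph{Hamiltonian} is a real function $h(t,x,p)$ on $\R\times(T^*S^2\setminus0)$ which is positively homogeneous of degree one in $p$. We identify it with its restriction to $\R\times Y$. Thus the constant $1$ generates the geodesic flow of $g_0$. The flow of $h$ induces on $\R\times Y$ the vector field
\begin{equation}\label{Z}
Z=\partial_t+hX+(Vh)W-(Wh)V,
\end{equation}
whose divergence is $2Xh$. It changes $\log|p|$ at the rate $-Xh$. The derivative of another Hamiltonian $u$ along the flow is therefore
$$\X_hu:=Zu-(Xh)u.$$

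Let $\Psi=(\Psi_t)_{t\in\R}$ be a family of homogeneous symplectomorphisms of $T^*S^2\setminus0$, equivalently of contactomorphisms of $Y$. If $G$ has the flow $\varphi_{t,t_0}$, we write $\Psi^*G$ for the Hamiltonian with the flow $\Psi_t^{-1}\circ\varphi_{t,t_0}\circ\Psi_{t_0}$. We say that $\Psi$ \emph{conjugates} $G$ to $\Psi^*G$. One has $\Psi^*(G+R)=\Psi^*G+R\circ\Psi$. Given a Hamiltonian $u$, let $\Phi^r_t$ be the time-$r$ map of $u(t,\cdot)$ for frozen $t$. Then
\begin{equation}\label{lie}
\frac{d}{dr}(\Phi^r)^*G=-(\X_Gu)\circ\Phi^r .
\end{equation}
Both formulas follow by composing $p_t+G$ with the lift of the conjugacy to $T^*(\R\times S^2)$.

An isometry $\gamma(t,x)=(\pm t+t_0,\phi(x))$ in $\Isom(\R)\times\Isom(S^2,g_0)$ has the sign $\sgn\gamma=\pm1$. It acts on phase space by $(t,x,p)\mapsto(\pm t+t_0,\phi(x),\pm\phi_*p)$. Given a group $\Gamma$ of such maps, we call $h$ \emph{invariant} if $h\circ\gamma=h$, and $u$ \emph{equivariant} if $u\circ\gamma=\sgn(\gamma)u$, for all $\gamma\in\Gamma$. For invariant $h$ we have
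$$\X_h(u\circ\gamma)=\sgn(\gamma)\,(\X_hu)\circ\gamma .$$
The flow $\Phi^r$ of an equivariant function commutes with $\Gamma$.

\subsection{Lorentzian Geometry}

We call a Hamiltonian \emph{affine} if its only modes are $-1,0,1$. This means that
$$h=c(t,x)|p|+\langle p,\beta(t,x)\rangle$$
for a function $c$ and a time-dependent vector field $\beta$. If $c>0$, the orbits of $h$ are the light rays, parameterized by $t$, of the Lorentzian metric
$$g_h:=-c^2dt^2+g_0(dx-\beta\,dt,\,dx-\beta\,dt).$$
In particular $g_1=-dt^2+g_0$. If $h$ is invariant, so is $g_h$.

A spacetime is \emph{vicious} if there is a timelike loop through each point. Suppose that $h$ is close to $1$ and invariant under a map $(t,x)\mapsto(t+t_0,\phi(x))$ with $t_0>0$ and $\phi$ of finite order. In the quotient the $t$-lines are timelike loops. On its Abelian cover $\R\times S^2$ the function $t$ is a Cauchy temporal function. So the quotient is of class A.

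\section{Preceding Work}\label{preceding}

Guillemin \cite{gu76} proved that every odd function on the round $S^2$ is tangent to a conformal deformation through Zoll metrics. Ambrozio, Marques and Neves \cite{amn} extended this to minimal hypersurfaces. Both proofs use the Nash--Moser theorem and an elliptic operator attached to a family of closed submanifolds. The monograph \cite{gu89} develops the linear theory for the Zollfrei problem on $M_{2,1}$, where the corresponding X-ray transform is a degenerate Fourier integral operator. We know of no earlier solution of the nonlinear problem. For the topology of Zollfrei $3$-manifolds see \cite{suhrz}.

Donnay \cite{don} and Burns and Gerber \cite{bg} constructed metrics on $S^2$ with positive metric entropy. Their examples have regions of negative curvature. Knieper and Weiss \cite{kw} found convex surfaces with positive \emph{topological} entropy. Burago and Ivanov \cite{bi} obtained positive metric entropy for reversible \emph{Finsler} perturbations of round spheres of higher dimension. For these and related questions see the survey \cite{bm}. We will use the solution of Herman's conjecture.

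\begin{theorem}[Berger and Turaev \cite{bt}]\label{BT}
Every $C^\infty$-neighborhood of the identity in the group of smooth area preserving diffeomorphisms of the closed disc contains a map with positive metric entropy.
\end{theorem}

Rifford \cite{rif} proved the closing lemma for geodesic flows in the $C^1$-topology on metrics. Irie \cite{ir15} proved the $C^\infty$ closing lemma for Reeb flows in dimension three. For Riemannian surfaces his argument gives closed geodesics which are dense in the surface, but it does not control their directions. We need his result in the following form.

\begin{theorem}[Irie \cite{ir15,ir22}]\label{irie}
Let $\lambda$ be a contact form on a closed $3$-manifold and let $f\ge0$ be a smooth function, $f\not\equiv0$. Then for some $r\in[0,1]$ the form $(1+rf)\lambda$ has a closed Reeb orbit which meets the support of $f$.
\end{theorem}

Our linear estimate rests on the commutator behind \eqref{gk}, which Guillemin and Kazhdan used in negative curvature. Carleman weights in the Fourier index were introduced, again in negative curvature, by Paternain and Salo \cite{ps}. The holomorphic extension of functions into the fibres comes from the twistor approach to geodesic flows, see \cite{lm} and \cite{blp}. The iteration is Moser's \cite{mo}, with a loss of derivatives that grows linearly as in \cite{lz}.

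\section{Dynamical Properties of Class A Spacetimes}\label{results}

\subsection{Realization results}

\begin{definition}
Let $\Gamma$ be a closed subgroup of $\Isom(\R)\times\Isom(S^2,g_0)$ which contains a translation $(t,x)\mapsto(t+T,x)$ with $T>0$. The pair $(g_0,\Gamma)$ is \emph{admissible} if one of the following holds:
\begin{itemize}
\item[(I)] $g_0$ is the round metric of curvature $1$;
\item[(II)] $g_0$ has positive curvature and $\Gamma$ contains all time translations.
\end{itemize}
\end{definition}

\begin{theorem}\label{main}
Let $(g_0,\Gamma)$ be admissible. For all $\ell\in\N$ and $\delta>0$ there are $m\in\N$ and $\delta'>0$ with the following property. For every invariant Hamiltonian $G$ with $\|G-1\|_{C^m}<\delta'$ there are a smooth invariant affine Hamiltonian $h$ and a smooth conjugacy $\Psi$, commuting with $\Gamma$, such that
$$\Psi^*G=h,\qquad \|h-1\|_{C^\ell}<\delta,\qquad \|\Psi-\id\|_{C^\ell}<\delta .$$
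In particular the flow of $G$ is conjugate to the light ray flow of the metric $g_h$, which is of class A on $(\R/T\Z)\times S^2$.
\end{theorem}

\begin{theorem}\label{curves}
Let $(g_0,\Gamma)$ be admissible. Let $u$ be an equivariant Hamiltonian such that $a:=\X_1u$ is affine. Then there is a smooth curve
$$h_\tau=1+\tau a+O(\tau^2),\qquad |\tau|\text{ small},$$
of invariant affine Hamiltonians, each conjugate to $1$ by a conjugacy which commutes with $\Gamma$.
\end{theorem}

The proofs are given in sections \ref{iteration} and \ref{linear}. We first discuss the consequences.

\subsection{Zollfrei metrics}

Let $g_0$ be round. Let $\Gamma$ be discrete, act freely on $\R\times S^2$, and contain the translation by some $T\in2\pi\N$. We call $(\R\times S^2,g_1)/\Gamma$ a \emph{standard model}. It is Zollfrei. Compactified Minkowski space $M_{2,1}$ is the standard model for the group generated by
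$$\sigma(t,x)=(t+\pi,-x).$$
An \emph{infinitesimal Zollfrei deformation} is a symmetric $2$-tensor $\dot g$ such that $\int\dot g(\gamma',\gamma')\,dt=0$ for every closed light ray $\gamma$.

\begin{corollary}\label{zoll}
Every infinitesimal Zollfrei deformation of a standard model, in particular of $M_{2,1}$, is the derivative at $\tau=0$ of a smooth curve of Zollfrei metrics through $g_1$.
\end{corollary}

\begin{proof}
Define an invariant function on $\R\times Y$ by
$$a(\dot g)(t,x,p):=-\tfrac12\dot g(\partial_t+p,\partial_t+p).$$
It has modes $|j|\le2$ and determines $\dot g$ up to a multiple of $g_1$. For a vector field $\xi$ tangent to the spheres we have $a(L_\xi g_1)=-\X_1\langle p,\xi\rangle$, and the mode $2$ of this function is $-\eta_+\langle p,\xi\rangle_1$. By lemma \ref{eta} and averaging over $\Gamma$ we find an invariant $\xi$ such that $a:=a(\dot g-L_\xi g_1)$ is affine.

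The integrals of $a$ over the closed light rays still vanish. So, with $\varphi_r$ the geodesic flow,
$$u(t,y):=\frac1T\int_0^Tr\,a(t+r,\varphi_ry)\,dr$$
solves $\X_1u=a$. After averaging, $u$ is equivariant. Let $h_\tau$ be the curve from theorem \ref{curves}. The flow of $h_\tau$ over time $T$ is conjugate to $\varphi_T=\id$. Hence $g_{h_\tau}$ is Zollfrei.

The derivative $\dot g'$ of $g_{h_\tau}$ at $0$ satisfies $a(\dot g')=a$. Thus $\dot g=\dot g'+L_\xi g_1+\lambda g_1$ for an invariant function $\lambda$. The curve $e^{\tau\lambda}(\exp\tau\xi)^*g_{h_\tau}$ is as required.
\end{proof}

Green \cite{green} proved that a surface on which the geodesics from each point refocus as on the sphere is round. This rigidity is lost as soon as the metric may depend on time.

\begin{corollary}\label{wieder}
Arbitrarily close to the Einstein universe in the $C^\infty$-topology there are $\sigma$-invariant metrics on $\R\times S^2$ which are not conformally flat, and in which all light rays through any point $(t,x)$ pass through $(t+\pi,-x)$.
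\end{corollary}

\begin{proof}
Let $y_l$ be a spherical harmonic of degree $l\ge2$. Let $\omega>l$ be an integer with $\omega\equiv l$ modulo $2$, and set $a:=\cos(\omega t)\,y_l(x)$. This function is $\sigma$-invariant. Along a great circle $y_l$ has only frequencies of modulus at most $l$, so the integrals of $a$ over the closed light rays vanish.

As before we obtain $h_\tau=1+\tau a+O(\tau^2)$ and conjugacies commuting with $\sigma$. The map $\varphi_\pi$ is the lift of the antipodal map. Since $\Psi_{t+\pi}\circ\varphi_\pi=\varphi_\pi\circ\Psi_t$, the flow of $h_\tau$ from $t$ to $t+\pi$ equals $\varphi_\pi$. This is the refocusing property.

For a metric $-c^2dt^2+g_0$ the slices are totally geodesic. The Schouten tensor $\mathsf P$ has no mixed components, and the trace-free part of $\mathsf P_{ij}$ is that of $-c^{-1}\operatorname{Hess}c$. The component $\nabla_t\mathsf P_{ij}-\nabla_i\mathsf P_{tj}$ of the Cotton tensor equals $\partial_t\mathsf P_{ij}$. Hence the $\tau$-derivative of the Cotton tensor of $g_{h_\tau}$ at $0$ contains the trace-free part of $-\operatorname{Hess}\partial_ta$. This is not zero because $l\ge2$.
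\end{proof}

\subsection{Convex surfaces}

If $G>0$ does not depend on $t$, its flow on $\{G=1\}$ is the Reeb flow of $\alpha/G$. This includes all Finsler geodesic flows. We call $G$ \emph{reversible} if $G\circ\iota=G$.

\begin{corollary}\label{finsler}
Let $g_0$ have positive curvature and let $G\in C^\infty(Y)$ be sufficiently close to $1$. Then the Reeb flow of $\alpha/G$ is smoothly conjugate to the geodesic flow of a Randers metric. If $G$ is reversible, it is smoothly conjugate to the geodesic flow of a Riemannian metric $c^{-2}g_0$.

The conjugacy preserves time and the contact forms. The new metric can be chosen arbitrarily $C^\infty$-close to $g_0$, and the conjugacy arbitrarily $C^\infty$-close to the identity, if $G$ is sufficiently $C^\infty$-close to $1$.
\end{corollary}

\begin{proof}
Apply theorem \ref{main}, with $\Gamma$ the group of time translations in the first case and $\Gamma=\Isom(\R)$ in the second. Then $\Psi$ does not depend on $t$, and $G\circ\Psi=c|p|+\langle p,\beta\rangle$. This is the Hamiltonian of a Randers metric. In the second case invariance forces $\beta=0$.
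\end{proof}

\begin{corollary}\label{entropy}
Every $C^\infty$-neighborhood of the round metric on $S^2$ contains a Riemannian metric whose geodesic flow has positive entropy with respect to the Liouville measure. In particular there are convex surfaces with positive metric entropy.
\end{corollary}

\begin{proof}
We insert a disc map into the round flow, in the manner of \cite{abhs}. The manifold $Y$ is a circle bundle over the sphere of oriented great circles. Choose a small disc $D$ in the base which is disjoint from its image under reversal. Over $D$ we have $\alpha=d\theta+\lambda$, where $\theta\in\R/2\pi\Z$ and $d\lambda$ is an area form on $D$.

Theorem \ref{BT} gives a map of a smaller closed disc which has positive metric entropy and is as close to the identity as we wish. Extend its generating function and cut it off. The map then becomes the restriction of the time-$2\pi$ map of a $C^\infty$-small Hamiltonian $k(\theta,z)$, periodic in $\theta$ and compactly supported in $D$.

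Let $\alpha':=\alpha+k\,d\theta$ over $D$. Over the reversed disc define $\alpha'$ by $\iota^*\alpha'=-\alpha'$, and put $\alpha':=\alpha$ elsewhere. For the appropriate sign of $k$, the return map of the Reeb flow of $\alpha'$ to $\{\theta=0\}$ is the extended disc map. By Abramov's formula this Reeb flow has positive entropy with respect to $\alpha'\wedge d\alpha'$.

The isotopy in Gray's stability theorem for the segment from $\alpha$ to $\alpha'$ commutes with $\iota$. So $\alpha'$ is diffeomorphic to $\alpha/G$, with $G$ reversible and $C^\infty$-close to $1$. Now apply corollary \ref{finsler}. The conjugacy preserves the contact volume, and hence the entropy.
\end{proof}

\begin{corollary}\label{closing}
Let $g_0$ be a metric of positive curvature on $S^2$ and let $U$ be a nonempty open set of tangent directions. Every $C^\infty$-neighborhood of $g_0$ contains a conformal metric which has a closed geodesic tangent to a direction in $U$.

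For a residual set in the space of smooth metrics of positive curvature on $S^2$, the closed geodesics are dense in the unit tangent bundle.
\end{corollary}

\begin{proof}
Regard $U$ as a subset of $Y$, and let $U'$ be a nonempty open set with closure in $U$. Choose a $C^\infty$-small function $f\ge0$, $f\not\equiv0$, with $f\circ\iota=f$ and support in $U'\cup\iota(U')$. By theorem \ref{irie} some form $(1+rf)\alpha$ has a closed orbit meeting $U'\cup\iota(U')$. Either this orbit or its reverse meets $U'$.

A closed orbit is disjoint from its reverse, since otherwise $\iota$ would have a fixed point on it. We may therefore make the orbit nondegenerate by a small perturbation supported near it, and copy the perturbation by $\iota$. Corollary \ref{finsler} now gives a conformal metric close to $g_0$ with a nondegenerate closed geodesic through $U$.

Having such a geodesic is an open condition on the metric. The second claim follows from Baire's theorem, applied to a countable basis of sets $U$.
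\end{proof}

\begin{corollary}\label{flex}
Let $g_0$ be a metric of positive curvature on $S^2$. There is an infinite-dimensional space of functions $a$ on $S^2$ with the following property. There is a smooth curve of metrics $c_\tau^{-2}g_0$, with $c_\tau=1+\tau a+O(\tau^2)$, whose geodesic flows are all smoothly conjugate to that of $g_0$. For $a$ outside a subspace of dimension at most six, these metrics are not isometric to $g_0$ for small $\tau\ne0$.
\end{corollary}

\begin{proof}
Let $n$ be odd. By lemma \ref{eta} we can choose $0\neq v_n\in\Omega_n$ with $\eta_+v_n=0$, and then solve $\eta_+v_{j-2}=-\eta_-v_j$ for $j=n,n-2,\dots,3$. The sum $v=v_1+v_3+\dots+v_n$ satisfies $Xv=\eta_-v_1\in\Omega_0$.

As $n$ varies, these sums span an infinite-dimensional complex space. The operator $X$ is injective on it, because $Xv=0$ implies that $\eta_-$ annihilates the lowest mode of $v$. So the functions $a=X\re v$ span an infinite-dimensional real space. As $\re v$ is odd under $\iota$, theorem \ref{curves} applies with $\Gamma=\Isom(\R)$.

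The metrics which are conformal and isometric to $g_0$ form an orbit of the M\"obius group. This group acts properly on conformal metrics, so the orbit is an embedded submanifold of dimension at most six. A curve which is not tangent to it leaves it.
\end{proof}

\begin{remark}\rm
Our method uses smoothing operators, the positivity of the curvature and the fact that the fibres of $Y$ are circles. We make no claim about real analytic metrics, other surfaces or higher dimensions. The metrics of corollary \ref{entropy} are not claimed to be ergodic.
\end{remark}

\section{Proof of Theorems \ref{main} and \ref{curves}}\label{iteration}

We treat both theorems at once by adding a parameter $\tau\in\R/2\pi\Z$. From now on functions live on the closed $5$-manifold
$$Q:=(\R/2\pi\Z)\times(\R/T\Z)\times Y .$$
In case (II) all functions are independent of $t$. The group $\Gamma$ acts on $Q$ through a compact quotient and fixes $\tau$.

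\begin{proposition}\label{param}
Let $(g_0,\Gamma)$ be admissible and let $\chi$ be a smooth function of $\tau$. For all $\ell$ and $\delta>0$ there are $m$ and $\delta'>0$ with the following property. Let $h_0$ and $R_0$ be invariant functions on $Q$, with $h_0$ affine and
$$\|h_0-1\|_{C^m}+\|R_0\|_{C^m}<\delta'.$$
Then there are a smooth invariant affine function $w$ and a smooth family of conjugacies $\Psi$, commuting with $\Gamma$, such that
$$\Psi^*(h_0+\chi R_0)=h_0+\chi w,\qquad \|w\|_{C^\ell}+\|\Psi-\id\|_{C^\ell}<\delta.$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\chi=1$, $h_0=1$ and $R_0=G-1$, and evaluate at $\tau=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{curves}]
Let $\Phi^r$ be the flow of $u$. By \eqref{lie} we have $(\Phi^{-r})^*1=1+ra+r^2R(r)$, with $R$ smooth and invariant. Substitute $r=r_0\sin\tau$. For small $r_0>0$ the proposition applies to
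$$\chi=\sin^2\tau,\qquad h_0=1+r_0\sin\tau\cdot a,\qquad R_0=r_0^2\,R(r_0\sin\tau).$$
Near $\tau=0$ we use $r$ as the parameter of the resulting curve.
\end{proof}

\subsection{The linearized equation}

Let
$$\Delta:=-(\partial_\tau^2+\partial_t^2+X^2+W^2+V^2),\qquad \Lambda:=1+N^{-2}\Delta\quad(N\ge1).$$
The operator $\Delta$ is elliptic and commutes with $V$ and with $\Gamma$. In case (I) it also commutes with $X$ and $W$. The norm $\|\Lambda^sf\|$ is equivalent to $\sum_{r\le2s}N^{-r}\|f\|_{H^r}$, uniformly in $N$.

\begin{proposition}\label{lin}
There is $\e>0$ with the following property. For every integer $s\ge1000$ there is an integer $s'\ge s$, and for every $M$ there is $N(s,M)$, such that the following holds for $N\ge N(s,M)$. Let $h$ be an invariant affine function on $Q$ with
\begin{equation}\label{hyp}
\|h-1\|_{C^{10}}\le\e,\qquad \|h\|_{C^{10+l}}\le MN^l\quad(0\le l\le 2s).
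\end{equation}
Then every smooth invariant real function $R$ can be written as $R=\X_hu+w$, with $u$ real and equivariant, $w$ invariant and affine, and
$$\|\Lambda^su\|+\|\Lambda^{s-1}w\|\le N^{s/100}\|\Lambda^{s'}R\| .$$
\end{proposition}

It is essential that $\e$ does not depend on $s$. The solution $(u,w)$ does depend on $s$ and $N$, and has only finite regularity. The proof is the subject of section \ref{linear}.

\subsection{Proof of Proposition \ref{param}}

In this subsection subscripts count the steps of the iteration and do not denote modes. Let $N_{n+1}=N_n^{3/2}$ with $N_0$ large. We will choose integers $1000\le s_0\le s_1\le\dots$ with $s_{n+1}\le s_n+1$.

Suppose that $h_n$ and $R_n$ are given. Apply proposition \ref{lin} to them, with $s=s_n$ and $N=N_n^{5/4}$. Let $u_n,w_n$ be the images of the solution $u,w$ under the spectral projection of $\Delta$ onto $[0,N_{n+1}^2]$. They are smooth and keep the symmetries of $u,w$, and $w_n$ is affine. Let $\Phi_n^r$ be the flow of $\chi u_n$, and set
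\begin{equation}\label{step}
h_{n+1}:=h_n+\chi w_n,\qquad R_{n+1}:=R_n\circ\Phi^1_n-\int_0^1(\X_{h_n}u_n)\circ\Phi_n^r\,dr-w_n .
\end{equation}
By \eqref{lie},
\begin{equation}\label{conj}
(\Phi_n^1)^*(h_n+\chi R_n)=h_{n+1}+\chi R_{n+1}.
\end{equation}
We prove by induction that
\begin{gather}
\|R_n\|_{C^0}\le N_n^{-s_n/10},\label{indA}\\
\|R_i\|_{C^1}\le1,\qquad \|u_i\|_{C^l}+\|w_i\|_{C^l}\le C_lN_{i+1}^{l+3}N_i^{-s_i/12}\qquad(i<n,\ l\ge0).\label{indB}
\end{gather}
Here $C_l$ denotes constants which depend only on $l$ and on $g_0,T,\chi$. Constants $M_l$ may also depend on the $C^{l+10}$-norms of $h_0$ and $R_0$. Neither depends on $n$, $N_0$ or the $s_i$.

\emph{Step 1: the high norms.} Since $s_i\ge1000$, \eqref{indB} gives $\|u_i\|_{C^l}+\|w_i\|_{C^l}\le C_lN_{i+1}^{l-50}$. If $N_0$ is large and $\|h_0-1\|_{C^{10}}\le\e/2$, we obtain
$$\|h_n-1\|_{C^{10}}\le\e,\qquad \|h_n\|_{C^{10+l}}\le M_lN_n^l .$$
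The standard tame estimates for products and flows \cite{ham} read
\begin{align*}
\|\X_{h_i}u_i\|_{C^l}&\le C_l(\|u_i\|_{C^{l+1}}+\|h_i\|_{C^{l+1}}\|u_i\|_{C^1}),\\
\|f\circ\Phi_i^r\|_{C^l}&\le C_l(\|f\|_{C^l}+\|f\|_{C^1}\|u_i\|_{C^{l+1}}).
\end{align*}
Inserted in \eqref{step}, they give $\|R_{i+1}\|_{C^l}\le C_l\|R_i\|_{C^l}+M_lN_{i+1}^l$. For $l\ge1$ we have $C_l(N_i/N_{i+1})^l\le\frac12$, except for a number of indices $i$ which is bounded in terms of $l$. After enlarging $M_l$ we conclude that
\begin{equation}\label{high}
\|R_n\|_{C^l}\le M_lN_n^l .
\end{equation}

\emph{Step 2: the new correction.} Write $s=s_n$. Let $C_s$ denote constants which depend on $s$ and on the $M_l$ with $l\le2s'$. By step 1, proposition \ref{lin} is applicable once $N_n$ exceeds such a constant. From \eqref{indA} and \eqref{high},
$$\|\Lambda^{s'}R_n\|\le C_s(\|R_n\|+N^{-2s'}\|R_n\|_{C^{2s'}})\le C_s(N_n^{-s/10}+N_n^{-s'/2})\le C_sN_n^{-s/10}.$$
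The embedding $H^{l+3}\subset C^l$ gives $\|R_n\|_{C^1}\le C_sN^4N_n^{-s/10}=C_sN_n^{5-s/10}$. Proposition \ref{lin} gives
$$\|\Lambda^su\|+\|\Lambda^{s-1}w\|\le C_sN_n^{s/80-s/10}\le N_n^{-s/12}$$
for large $N_n$. By the same embedding, \eqref{indB} holds for $i=n$.

\emph{Step 3: the new error.} The truncation error satisfies
$$\|u-u_n\|_{C^1}+\|w-w_n\|_{C^1}\le C_sN_{n+1}^4(N/N_{n+1})^{2s-2}\le C_sN_n^{7-s/2}.$$
Since $R_n=\X_{h_n}u+w$, formula \eqref{step} yields
\begin{align*}
\|R_{n+1}\|_{C^0}&\le\|R_n-\X_{h_n}u_n-w_n\|_{C^0}+C\|u_n\|_{C^1}\big(\|R_n\|_{C^1}+\|u_n\|_{C^2}\big)\\
&\le C_s\big(N_n^{7-s/2}+N_n^{14-s/6}\big).
\end{align*}
For $s\ge1000$ we have $\frac s6-14>\frac3{20}(s+1)$. So $\|R_{n+1}\|_{C^0}\le N_{n+1}^{-(s+1)/10}$ for large $N_n$. This is \eqref{indA} at step $n+1$, both for $s_{n+1}=s$ and for $s_{n+1}=s+1$.

\emph{Step 4: the choice of the constants.} We have shown that step $n$ can be carried out whenever $N_n\ge N_*(s_n)$. The threshold $N_*(s)$ depends only on $s$ and on the $C^{2s'+10}$-norms of $h_0$ and $R_0$.

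Choose $s_0\ge\max\{1000,18(\ell+5)\}$ and $m:=2s_0'+10$. Choose $N_0$ large, and above the threshold $N_*(s_0)$ for all data with $\|h_0-1\|_{C^m}+\|R_0\|_{C^m}\le1$. Put $\delta':=\min\{\e/2,N_0^{-s_0/10}\}$, so that \eqref{indA} holds for $n=0$. Finally set $s_{n+1}:=s_n+1$ if $N_{n+1}\ge N_*(s_n+1)$, and $s_{n+1}:=s_n$ otherwise. The iteration then never stops, and $s_n\to\infty$.

By \eqref{indB} the series $\sum_n(\|u_n\|_{C^l}+\|w_n\|_{C^l})$ converges for every $l$. For $l=\ell+1$ its sum tends to $0$ as $N_0\to\infty$. So $\sum w_n$ and $\Phi_0^1\circ\dots\circ\Phi_n^1$ converge in $C^\infty$, to limits $w$ and $\Psi$ which satisfy the required bound if $N_0$ is large. By \eqref{conj} and \eqref{indA} we have $\Psi^*(h_0+\chi R_0)=h_0+\chi w$. \qed

\section{Proof of Proposition \ref{lin}}\label{linear}

Fix $h$ as in \eqref{hyp}, and let $c$ be its mode $0$. We use the following conventions.
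\begin{itemize}
\item $C$ denotes constants which depend only on $g_0$ and $T$. Constants $C_s$ may also depend on $s$ and $M$.
\item $o(1)$ denotes quantities which tend to $0$ as $N\to\infty$ for fixed $s$ and $M$, uniformly in everything else.
\item $\nabla:=(\partial_t,X,W,V)$. It does not contain $\partial_\tau$. A vector field is \emph{tangential} if it is a combination of these four fields.
\item An operator is \emph{banded} if it shifts modes by at most $n_0$, where $n_0\ge3$ is a fixed absolute constant. We put $[f]_j:=\max_{|i-j|\le n_0}\|f_i\|$.
\item $\vartheta:=\e$ in case (I) and $\vartheta:=1$ in case (II).
\end{itemize}

The formal adjoint of $\X_h$ is $-P$, where $P:=Z+3Xh$. Our aim is an estimate for $P$ on functions with modes $j\ge2$.

\subsection{A family of commutator inequalities}

Since $h$ is affine, \eqref{Z} becomes
\begin{equation}\label{Zmodes}
Z=\partial_t+2h_1\eta_-+2h_{-1}\eta_++c(\eta_++\eta_-)-(Wh)V .
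\end{equation}
Write $Z=\sum_{|n|\le2}Z^{(n)}$, where $Z^{(n)}$ raises the mode by $n$. For $\rho\in\R$ let
$$Z_\rho:=e^{-\rho J}Ze^{\rho J}=\sum_ne^{-n\rho}Z^{(n)},$$
and define $P_\rho$ likewise. The complex vector field $Z_\rho$ has the complex conjugate $Z_{-\rho}$. For $|\rho|\le1$, the operators $P_\rho-Z_\rho$ and $P_\rho^*+Z_{-\rho}$ are therefore functions which are $O(\e)$ in $C^1$.

\begin{lemma}\label{bracket}
For $0\le\rho\le1$,
$$[Z_\rho,Z_{-\rho}]=\sinh(2\rho)KJ+\rho\,aJ+b\,(Z_{-\rho}-Z_\rho)+\rho^3E .$$
Here $a,b$ are functions and $E$ is a tangential vector field. They depend on $\rho$, are banded, and are bounded by $C\e$.
\end{lemma}

\begin{proof}
For $h=1$ we have $Z_\rho=\partial_t+e^{-\rho}\eta_++e^\rho\eta_-$, and the bracket equals $\sinh(2\rho)KJ$. In general the bracket differs from this by a banded tangential field which is $O(\e)$, and which is analytic and odd in $\rho$.

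The linear term of the bracket is $-2i\rho[Z,Z']$, where $Z':=[V,Z]$. From \eqref{Z} and $h+V^2h=c$ we compute
$$Z'=cW-(VWh)V,\qquad [Z,W]=(hK+W^2h)V-(WVh)W .$$
Since also $[Z,V]=-Z'$, the field $[Z,Z']$ is a combination of $V$ and $W$ alone. Thus
$$[Z_\rho,Z_{-\rho}]=\sinh(2\rho)KJ+\rho\,(O(\e)V+O(\e)W)+\rho^3E.$$
By \eqref{Zmodes}, $Z_{-\rho}-Z_\rho=-2ic\sinh(\rho)W+\rho\,O(\e)V$. We use this to eliminate $W$. All coefficients are polynomials in $h$, its derivatives, $K$ and $1/c$, and so they are banded.
\end{proof}

Conjugation by $\Lambda^s$ changes $P$, up to a small error, by $s$ times a bounded operator. Let
$$B_\rho:=\Lambda^{-1}[P_\rho,\Lambda],\qquad D_\rho:=P_\rho+sB_\rho .$$
Then $D_\rho e^{-\rho J}=e^{-\rho J}D_0$. We call a banded operator $A$ \emph{controlled} if
\begin{equation}\label{controlled}
\|AF\|\le C\vartheta\|F\|\qquad\text{and}\qquad\|AF\|\le CN^{-1}(\|\nabla F\|+\|F\|).
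\end{equation}
The next lemma is proved in the appendix.

\begin{lemma}\label{comm}
Let $0\le\rho\le1$. The following hold, with operator norms taken on $L^2$.
\begin{itemize}
\item[(i)] $\|\Lambda^{-s}P\Lambda^s-D_0\|=o(1)$. If $a$ is a mode of $Xh$ or of $Wh$, then $\|\Lambda^{-s}a\Lambda^s-a\|=o(1)$.
\item[(ii)] $B_\rho$, $B_\rho^*$ and $[P_\rho^*,B_\rho]$ are controlled.
\item[(iii)] $\|[B_\rho^*,B_\rho]\|=o(1)$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{level}
Let $\e$ be small and $0\le\rho\le1$. There is a controlled operator $A_\rho$ such that every smooth $F$ with modes $j\ge2$ satisfies
\begin{multline*}
\tfrac12\|D_\rho^*F\|^2+K_0\,\rho\,\langle JF,F\rangle\\
\le2\|D_\rho F\|^2+(C\e+o(1))\|F\|^2+\rho^3|\langle EF,F\rangle|+s\,|\langle A_\rho F,F\rangle| .
\end{multline*}
\end{lemma}

\begin{proof}
We drop the index $\rho$ from $D$, $P$ and $B$. We have
$$\|DF\|^2-\|D^*F\|^2=\langle[P^*,P]F,F\rangle+2s\re\langle[P^*,B]F,F\rangle+s^2\langle[B^*,B]F,F\rangle .$$
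The last term is $o(1)\|F\|^2$. Further $[P^*,P]=[Z_\rho,Z_{-\rho}]+O(\e)$, and we insert lemma \ref{bracket}.

Since $a$ is banded and all modes of $F$ are positive, $|\langle aJF,F\rangle|\le C\e\langle JF,F\rangle$. So for small $\e$ the first two terms in lemma \ref{bracket} contribute at least $K_0\rho\langle JF,F\rangle$. In the third term we write
$$Z_{-\rho}-Z_\rho=-(D+D^*)+s(B+B^*)+O(\e).$$
The part containing $D+D^*$ contributes at most $C\e(\|DF\|^2+\|D^*F\|^2+\|F\|^2)$. The claim follows with $A_\rho:=2[P^*,B]+b(B+B^*)$.
\end{proof}

\subsection{The weight}

We will apply lemma \ref{level} to $F=e^{-\rho J}f$ and integrate over $\rho$. The difficulty is the last term, which grows with $s$. On high modes we absorb it by a steep weight in $\rho$. On low modes we absorb it by a gain of derivatives. Define integers $k$, $L$, $\nu$ by
$$\begin{array}{llll}
\text{case (I):}& k=\lceil s/100\rceil,& L=\lceil N^{1/4}\rceil,&\nu=2,\\[2pt]
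\text{case (II):}& k=\lceil C_1s\rceil,& L=\lceil N/\log N\rceil,&\nu=1.
\end{array}$$
The constant $C_1$ is chosen below and depends only on $g_0$ and $T$. In both cases $1/L=o(1)$ and $L^\nu/N=o(1)$. Put
$$\mu(\rho):=\min\{1,L\rho\}^k,\qquad \mu_j:=\int_0^1\mu(\rho)e^{-2j\rho}\,d\rho,\qquad \|f\|_\mu^2:=\sum_j\mu_j\|f_j\|^2 .$$
Then $\mu_{j+1}\le\mu_j\le e^2\mu_{j+1}$. Hence a banded operator on $L^2$ is also bounded for $\|\cdot\|_\mu$, with comparable norm, and $\sum_j\mu_j[f]_j^2\le C\|f\|_\mu^2$. Let $\Theta_j$ stand for a constant $C$ if $j\le L$, and for a constant $C_s$ if $j>L$.

\begin{lemma}\label{weight}
Let $j\ge2$.
\begin{itemize}
\item[(i)] $\mu(\rho)e^{-2j\rho}\ge e^{-4}\mu(1/j)$ on $[1/j,2/j]$. In particular $\mu_j\ge e^{-4}\mu(1/j)/j$.
\item[(ii)] $\int_0^1(1+j^3\rho^3)\mu(\rho)e^{-2j\rho}\,d\rho\le\Theta_j\,\mu(1/j)/j$.
\item[(iii)] $\int_0^1j\rho\,\mu(\rho)e^{-2j\rho}\,d\rho\ge\mu_j/C$. For $j\ge kL$ this integral is at least $k\mu_j/8$.
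\end{itemize}
\end{lemma}

\begin{proof}
Part (i) holds because $\mu$ is nondecreasing. For (ii) use $\mu(\rho)\le\mu(1/j)\max\{1,j\rho\}^k$. If $j\le L$, use $\mu\le1=\mu(1/j)$ instead.

For (iii) consider the measure $\mu e^{-2j\rho}d\rho$. The interval $[0,1/j]$ has mass at most $\mu(1/j)/j$, which is at most $e^4$ times the mass of $[1/j,2/j]$. This gives the first claim. If $j\ge kL$, the density is increasing on $[0,k/(2j)]$. So at most half of the mass lies in $[0,k/(4j)]$.
\end{proof}

\subsection{The gain of derivatives}

Let $f$ be smooth with modes $j\ge2$. Set $F_\rho:=e^{-\rho J}f$ and
$$\Xi^2:=\|f\|_\mu^2+\int_0^1\mu\,\|D_\rho^*F_\rho\|^2d\rho .$$

\begin{lemma}\label{gain}
For small $\e$,
\begin{align}
\sum_j\mu_j\,j^{-2\nu}\|\nabla f_j\|^2&\le C_s\,\Xi^2,\label{G1}\\
\sum_{j\le kL+n_0}\mu_j\,N^{-2}\|\nabla f_j\|^2&\le o(1)\,\Xi^2,\label{G2}\\
\sum_{j<L}\mu_j\,j^{-4}\|\nabla f_j\|^2&\le(C+o(1))\,\Xi^2.\label{G3}
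\end{align}
\end{lemma}

\begin{proof}
We have $Z_{-\rho}F_\rho=e^{-\rho J}Z_{-2\rho}f$. The mode $j$ of this function is $e^{-j\rho}q_j(\rho)$, where
$$q_j(\rho):=\sum_{|n|\le2}e^{2n\rho}Z^{(n)}f_{j-n}.$$
For $j\ge2$ let $\pi_j^2:=j\int_{1/j}^{2/j}\|q_j\|^2d\rho$. The function $r\mapsto q_j(r/j)$ solves a linear differential equation of order five with constant coefficients. These coefficients depend continuously on $1/j\in[0,\frac12]$. By compactness,
$$\|q_j^{(i)}(0)\|\le Cj^i\pi_j\qquad(i=0,1,2).$$
Put $\zeta_j^\pm:=c\,\eta_\pm f_{j\mp1}$. By \eqref{Zmodes}, up to terms of norm at most $Cj[f]_j$,
\begin{gather*}
q_j(0)=\partial_tf_j+2h_1\eta_-f_j+2h_{-1}\eta_+f_j+\zeta_j^++\zeta_j^-,\\
q_j'(0)=2(\zeta_j^+-\zeta_j^-),\qquad q_j''(0)=4(\zeta_j^++\zeta_j^-).
\end{gather*}
The last two equations bound $\zeta^\pm_j$. Applied to $j+1$, they bound $\eta_+f_j$. Then \eqref{gk} bounds $\eta_-f_j$, and the first equation bounds $\partial_tf_j$. The result is
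\begin{equation}\label{grad2}
j^{-2}\|\nabla f_j\|\le C(\pi_j+\pi_{j+1}+[f]_j+[f]_{j+1}).
\end{equation}
In case (II) we have $\partial_tf=0$, and we can bound $\zeta_j^+$ by the first two equations instead. Since $h_{\pm1}=O(\e)$, this gives
\begin{equation}\label{grad1}
j^{-1}\|\nabla f_j\|\le C(\pi_{j+1}+[f]_j+[f]_{j+1})+C\e\,(j+1)^{-1}\|\nabla f_{j+1}\| .
\end{equation}
By lemma \ref{weight}(i) and (ii),
\begin{equation}\label{pi}
\mu_j\pi_j^2\le\Theta_j\int_0^1\mu\,\|(Z_{-\rho}F_\rho)_j\|^2d\rho ,
\qquad\text{where }Z_{-\rho}=-D_\rho^*+sB_\rho^*+O(\e).
\end{equation}
Since $B^*_\rho$ is bounded, $\sum_j\mu_j\pi_j^2\le C_s\Xi^2$.

Now \eqref{G1} follows from \eqref{grad2} in case (I). In case (II) it follows from \eqref{grad1}, whose last term is absorbed after summation. The estimate \eqref{G2} follows from \eqref{G1}, because $(kL+n_0)^\nu/N=o(1)$.

For \eqref{G3} we need \eqref{pi} only for $j\le L$, where $\Theta_j=C$. The contribution of $sB_\rho^*$ then involves only the modes $j\le L+n_0$ of $f$. By the second bound in \eqref{controlled} and by \eqref{G2}, it is $o(1)\Xi^2$. So $\sum_{j\le L}\mu_j\pi_j^2\le(C+o(1))\Xi^2$, and \eqref{grad2} gives \eqref{G3}.
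\end{proof}

\subsection{The a priori estimate}

Let $\Pi_{\ge j}$ be the projection onto the modes $\ge j$.

\begin{proposition}\label{apriori}
If $\e$ is small, independently of $s$ and $M$, and if $N\ge N(s,M)$, then every smooth $f$ with modes $j\ge2$ satisfies
$$\|\Lambda^{-s}f\|_\mu\le C\,\|\Lambda^{-s}\,\Pi_{\ge1}Pf\|_\mu .$$
\end{proposition}

\begin{proof}
We first show that $\|f\|_\mu\le C\|D_0f\|_\mu$. Apply lemma \ref{level} to $F_\rho$ and integrate against $\mu\,d\rho$. The first term on the right becomes $2\|D_0f\|^2_\mu$. By lemma \ref{weight}(iii) the left hand side is at least
\begin{equation}\label{left}
C^{-1}\Xi^2+\frac{K_0k}{16}\sum_{j\ge kL}\mu_j\|f_j\|^2 .
\end{equation}

Since $E$ is banded, lemma \ref{weight}(i) and (ii) give
$$\int_0^1\mu\,\rho^3|\langle EF_\rho,F_\rho\rangle|\,d\rho\le C\e\sum_j\Theta_j\,\mu_j\,j^{-3}\|\nabla f_j\|\,[f]_j\le(C\e+o(1))\,\Xi^2 .$$
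Here we used \eqref{G3} for $j<L$. For $j\ge L$ we used $j^{-3}\le L^{-1}j^{-\nu}$ and \eqref{G1}.

In the term containing $A_\rho$ we also split $F_\rho$ into modes. For $j\le kL+n_0$ we use the second bound in \eqref{controlled} together with \eqref{G2}. For larger $j$ we use the first bound. This gives
$$s\int_0^1\mu\,|\langle A_\rho F_\rho,F_\rho\rangle|\,d\rho\le o(1)\,\Xi^2+C\vartheta s\sum_{j\ge kL}\mu_j\|f_j\|^2 .$$
None of the constants $C$ depends on $k$. The last sum is absorbed by \eqref{left} as soon as $C\vartheta s\le K_0k/16$. In case (I) this holds for small $\e$, for all $s$ at once. In case (II) it holds for a suitable $C_1$. For small $\e$ and large $N$ the multiples of $\Xi^2$ are absorbed as well. Hence $\|f\|_\mu\le C\|D_0f\|_\mu$.

By lemma \ref{comm}(i) we may replace $D_0$ by $\Lambda^{-s}P\Lambda^s$. The function $\Lambda^{-s}P\Lambda^sf$ has modes $j\ge0$. Its mode $0$ is $\Lambda^{-s}a\Lambda^sf_2$ with $a=3(Xh)_{-2}-2i(Wh)_{-2}$, and so has norm at most $(C\e+o(1))\|f_2\|$. Since $\mu_0\le e^4\mu_2$, this mode can be absorbed on the left. Finally we replace $f$ by $\Lambda^{-s}f$.
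\end{proof}

\subsection{Duality}

\begin{proof}[Proof of Proposition \ref{lin}]
Write $\|v\|^2_{1/\mu}:=\sum_j\mu_j^{-1}\|v_j\|^2$. By proposition \ref{apriori} the functional $\Pi_{\ge1}Pf\mapsto-\langle f,R\rangle$ is well defined on the images of smooth $f$ with modes $\ge2$. With respect to $\|\Lambda^{-s}\cdot\|_\mu$ its norm is at most $C\|\Lambda^s\Pi_{\ge2}R\|_{1/\mu}$. It is therefore represented by a function $u_+$ with modes $\ge1$. As $\X_h^*=-P$ and $\mu_j\le1$, we obtain
$$\Pi_{\ge2}\X_hu_+=\Pi_{\ge2}R,\qquad \|\Lambda^su_+\|\le\|\Lambda^su_+\|_{1/\mu}\le C\|\Lambda^s\Pi_{\ge2}R\|_{1/\mu}.$$

Let $u:=u_++\overline{u_+}$. The operator $\X_h$ shifts modes by at most $2$, so $\X_h\overline{u_+}$ has modes $\le1$. Hence $w:=R-\X_hu$ has no modes $\ge2$. Being real, it is affine. Now average $\sgn(\gamma)\,u\circ\gamma$ and $w\circ\gamma$ over the compact quotient of $\Gamma$. This makes $u$ equivariant and $w$ invariant. It preserves the equation and does not increase the norms.

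It remains to estimate the loss. Lemma \ref{weight}(i) gives $\mu_j^{-1}\le Cj\,(1+j/L)^k$. Moreover $J$ commutes with $\Lambda$, and $J^2\le N^2\Lambda$. With $s':=s+k$ it follows that
$$\|\Lambda^su\|\le C_sN^{1/2}(N/L)^{k/2}\|\Lambda^{s'}R\| .$$
By \eqref{hyp} and the Leibniz rule, $\|\Lambda^{s-1}w\|\le\|\Lambda^{s-1}R\|+C_sN\|\Lambda^su\|$. The total loss is thus at most $C_sN^{2+s/200}$ in case (I), and at most $C_sN^{3/2}(\log N)^{k/2}$ in case (II). For $s\ge1000$ and large $N$ both are less than $N^{s/100}$.
\end{proof}

\appendix
\section{Commutators with $\Lambda$}

We prove lemma \ref{comm}. Let $\partial^\kappa$ denote a product of $|\kappa|$ of the fields $\partial_\tau,\partial_t,X,W,V$. Elliptic regularity gives
\begin{equation}\label{ell}
\|\Lambda^{-i}\partial^\kappa\|+\|\partial^\kappa\Lambda^{-i}\|\le C_iN^{|\kappa|}\qquad(|\kappa|\le2i).
\end{equation}

\begin{proof}[Proof of Lemma \ref{comm}]
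(i) Put $P^{[0]}=P$ and $P^{[i]}=[P^{[i-1]},\Lambda]$. Then
$$\Lambda^{-s}P\Lambda^s=\sum_{i=0}^s\binom si\Lambda^{-i}P^{[i]},$$
and the first two terms add up to $D_0$. The operator $N^{2i}P^{[i]}$ is a sum of terms $\partial^\kappa\circ a_\kappa$ with $|\kappa|\le i+1$. The coefficient $a_\kappa$ involves at most $e:=2i+1-|\kappa|$ derivatives of the coefficients of $P$. By \eqref{ell} the corresponding term of $\Lambda^{-i}P^{[i]}$ has norm at most $C_sN^{1-e}\|h\|_{C^{e+1}}$. For $i\ge2$ we have $2\le e\le2s+1$, and \eqref{hyp} bounds this by $C_sN^{-1}$.

For a function $a$ the same expansion applies with $|\kappa|\le i$ and $e=2i-|\kappa|$. The terms with $i\ge1$ then have norm at most $C_sN^{-e}\|h\|_{C^{e+1}}\le C_sN^{-1}$.

(ii) All the operators are banded, because $\Lambda$ commutes with $J$. Write $B_\rho=N^{-2}\Lambda^{-1}\mathcal L$ with $\mathcal L:=[P_\rho,\Delta]$. The coefficients of $\mathcal L$ and their derivatives, as far as we need them, are $O(\vartheta)$. In case (I) this holds because $\Delta$ commutes with $\partial_t$ and $\eta_\pm$.

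Since $P_\rho$ contains no $\partial_\tau$, the operator $\mathcal L$ is of second order and has no term $\partial_\tau^2$. It is thus a sum of terms $\partial^\kappa\circ a\,\nabla$ and $\partial^\kappa\circ a$ with $|\kappa|\le1$. By \eqref{ell}, $N^{-2}\Lambda^{-1}\mathcal L$ satisfies both bounds in \eqref{controlled}. The operators $\mathcal L^*$ and $[P_\rho^*,\mathcal L]$ have the same form. We have
\begin{align*}
B_\rho^*&=N^{-2}\Lambda^{-1}\mathcal L^*+N^{-4}\Lambda^{-1}[\Delta,\mathcal L^*]\Lambda^{-1},\\
[P_\rho^*,B_\rho]&=N^{-2}\Lambda^{-1}[P_\rho^*,\mathcal L]-\Lambda^{-1}[P_\rho^*,\Lambda]\,B_\rho .
\end{align*}
In the first line $[\Delta,\mathcal L^*]$ has order three, so the last term has norm at most $C\vartheta N^{-1}$. In the second line $\Lambda^{-1}[P^*_\rho,\Lambda]$ is bounded by $C$. This proves (ii).

(iii) The formula for $B_\rho^*$ and its adjoint show that
$$B_\rho^*B_\rho=N^{-4}\Lambda^{-1}\mathcal L^*\mathcal L\Lambda^{-1}+O(N^{-1}).$$
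On the other hand $B_\rho B_\rho^*=N^{-4}\Lambda^{-1}\mathcal L\mathcal L^*\Lambda^{-1}$. As $[\mathcal L^*,\mathcal L]$ has order three, the difference is $O(N^{-1})$. Parts (ii) and (iii) use at most seven derivatives of $h$.
\end{proof}

\end{document}
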